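\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dK}{d_{\mathrm K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\law}{\stackrel{\mathrm{law}}{=}}

\begin{document}

\title[Winding number of a polymer on a cylinder]{Exact diffusivity and sharp central limit theorems for the winding number of a directed polymer on a cylinder}
\author{Claude}
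\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the effective diffusivity of the continuum directed polymer on a cylinder of circumference $L$, proving the replica predictions of Brunet and of Brunet and Derrida. For $L\ge1$, the winding number at time $T$ obeys an annealed central limit theorem if and only if $T\gg L^{3/2}$, and a quenched one if and only if $T\gg L^2$. Both rates of convergence are optimal. The mean square displacement is of order $T\min(L^{1/2},T^{1/3})$ for all $L,T\ge1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $\xi$ be a space-time white noise on a cylinder of circumference $L$, regarded as an $L$-periodic noise in the plane. The directed polymer of length $T$ is, formally, a Brownian path $w$ started at the origin and reweighted by $\exp\int_0^T\xi(t,w_t)dt$. Section~\ref{s.prep} gives the rigorous definition. The winding number $W_T$ is $w_T/L$ rounded towards zero. The law of $w_T$ given $\xi$ is called quenched, and its average over $\xi$ is called annealed. We set the inverse temperature $\beta$ equal to one. This loses nothing, since a rescaling turns the parameters $(\beta,L,T)$ into $(1,\beta^2L,\beta^4T)$.

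Gu and Komorowski \cite{GKw} proved that, for fixed $L$, the annealed law of $w_T/\sqrt T$ converges to a Gaussian whose variance is a Green--Kubo series. We evaluate this variance and allow $L$ to depend on $T$ in an arbitrary way. Define
\begin{equation}\label{e.sigma}
\sigma^2(L)=\frac4L\int_0^\infty\Big(r^2\coth r+\frac{r^3}{\sinh^2r}\Big)e^{-4r^2/L}dr.
\end{equation}
This is an increasing function, it is larger than $1$, and
\[
\sigma^2(L)=\frac{\sqrt{\pi L}}8+O(L^{-1})\qquad\text{as }L\to\infty.
\]
Write $\dK(X)$ for the Kolmogorov distance between the law of $X$ and $N(0,1)$. The constants $c,C>0$ below depend on neither $L$ nor $T$.

\begin{theorem}\label{t.annealed}
Let $L,T>0$, $\sigma=\sigma(L)$ and $\eps=L/(\sigma\sqrt T)$. Under the annealed measure,
\[
\big|\,\|w_T\|_2-\sigma\sqrt T\,\big|\le CL,\qquad \dK\Big(\frac{w_T}{\sigma\sqrt T}\Big)\le C\eps,
\]
and
\[
c\min(1,\eps)\le \dK\Big(\frac{LW_T}{\sigma\sqrt T}\Big)\le C\min(1,\eps).
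\]
In particular, for $L=L(T)\ge1$, the normalized winding number converges to $N(0,1)$ if and only if $T/L^{3/2}\to\infty$.
\end{theorem}

Formula \eqref{e.sigma} comes from a statement about free energies. Let $H_T(\theta)$ be the logarithm of the partition function with the additional weight $e^{\theta w_T}$.

\begin{theorem}\label{t.exact}
For $L>0$, $\theta\in\R$ and $m=|\theta|L$, the limit $R(\theta)=\lim_{T\to\infty}T^{-1}\Cov(H_T(0),H_T(\theta))$ exists, and
\begin{equation}\label{e.R}
R(\theta)=\frac1{2L^2}\int_0^\infty t(t+m)\Big(\coth\frac t2+\coth\frac{t+m}2\Big)e^{-t(t+m)/L}dt.
\end{equation}
The diffusion constant $\Sigma^2(L)=R(0)$ of the free energy is therefore
\begin{equation}\label{e.Sigma}
\Sigma^2(L)=\frac8{L^2}\int_0^\infty r^2\coth r\;e^{-4r^2/L}dr,
\end{equation}
and
\begin{equation}\label{e.brunet}
\sigma^2(L)=1-R''(0)=-L^2\frac{d}{dL}\Sigma^2(L).
\end{equation}
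\end{theorem}

The next result separates the thermal fluctuations from those due to the disorder. Let $M_T$ be the quenched mean of $w_T$. Let $d_T$ and $d_T'$ be the distances $\dK$ of $(w_T-M_T)/\sqrt T$ and $(LW_T-M_T)/\sqrt T$, computed under the quenched law.

\begin{theorem}\label{t.quenched}
For all $L,T>0$,
\[
\EE d_T+\EE d_T'\le \frac{CL}{\sqrt T},\qquad d_T'\ge c\min\Big(1,\frac L{\sqrt T}\Big)\quad\text{a.s.}
\]
For fixed $L$, both $d_T$ and $d_T'$ tend to zero almost surely as $T\to\infty$ along the integers. Moreover, with $a^2=\sigma^2(L)-1$,
\[
\dK\Big(\frac{M_T}{a\sqrt T}\Big)\le \frac{CL}{a\sqrt T}.
\]
\end{theorem}

The last theorem describes the passage from diffusive to super-diffusive behavior.

\begin{theorem}\label{t.cross}
For all $L,T\ge1$, under the annealed measure,
\[
c\,T\min(L^{1/2},T^{1/3})\le\|w_T\|_2^2\le C\,T\min(L^{1/2},T^{1/3}).
\]
\end{theorem}

\subsection{Context and motivation}
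Formula \eqref{e.Sigma} was obtained with the replica Bethe ansatz by Brunet and Derrida \cite{BD}; it is written in this form in \cite{DL}. Brunet \cite{B} used the same method to predict \eqref{e.sigma} and the relation between $\sigma^2$ and $\Sigma^2$. Related formulas for the exclusion process on a ring are in \cite{DM}. Three questions were left open in \cite{GKw}: the growth $\sigma^2(L)\asymp\sqrt L$ together with the crossover at $L\asymp T^{2/3}$, Brunet's relation, and the quenched behavior. The theorems above answer all three.

The closest rigorous results are the following. The central limit theorem for the free energy at fixed $L$ is in \cite{GK21}. Dunlap, Gu and Komorowski \cite{DGK} wrote $\Sigma^2$ as an expectation over three Brownian bridges. They deduced that $\Sigma^2(L)\asymp L^{-1/2}$ and found the order of the height variance for $L$ up to a small multiple of $T^{2/3}$. Gu and Komorowski \cite{GKe} obtained a bridge representation of $\sigma^2$ and checked Brunet's relation to the first orders in $\beta$. They left open the evaluation of both expectations, the relation itself, and the order of $\sigma^2(L)$, and they anticipated the quenched limit theorem. See also their survey \cite{GKs}. Corwin, Gu and Sorensen \cite{CGS} constructed the jointly invariant measures of the periodic KPZ equation and used them to describe the Gaussian limit of the heights with different slopes. Their measures are an essential input here. To our knowledge, the closed form \eqref{e.R} is new for $\theta\neq0$. On the whole line, the exponent $2/3$ is due to Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BQS}.

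\subsection{Sketch of proof}
We use no mixing estimate, and this is why the constants are uniform in $L$. The propagator is totally positive and periodic. Consequently, changing the endpoints of the polymer on the cylinder changes its displacement by at most $2L$, in every environment. The displacement is thus additive over independent time blocks up to an error $4L$. This resembles the setting of quasimorphisms along random walks \cite{BH}, and a doubling argument gives the Berry--Esseen bound. Total positivity also makes the quenched winding number a sum of independent Bernoulli and Poisson variables, by a theorem of Edrei \cite{E}. Deducing normal approximation from real zeros is a classical device, see \cite{P}.

To compute $R$, we use the explicit corrector of \cite{DGK,GKs}, but we do not evaluate its Dirichlet form. We pair it instead with the renormalized energy $\int(\partial_xh)^2$ of the height function. Under the Gaussian invariant measure, this pairing is a derivative with respect to the variance of the bridge. A symmetry of the measures of \cite{CGS} then reduces everything to a single bridge:
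\begin{equation}\label{e.key}
R(\theta)=\partial_L\ell(L,m)\big|_{m=\theta L},\qquad \ell(L,m)=\EE\log\int_0^Le^{X(x)}dx.
\end{equation}
Here $X$ is a Brownian bridge from $(0,0)$ to $(L,m)$ with variance $2$ per unit length. The integration by parts behind the pairing is close in spirit to that of Gu and Quastel \cite{GQ}. For Theorem~\ref{t.cross} we adapt the scheme of \cite{BQS,GKb}, and we compare increments with stationary ones as in \cite{CP}.

\subsection*{Organization of the paper}
Section~\ref{s.prep} defines the model and proves the almost additivity. Section~\ref{s.diff} computes the diffusion constants. The central limit theorems are proved in Section~\ref{s.clt}, and Theorem~\ref{t.cross} in Section~\ref{s.short}. Section~\ref{s.dis} lists what remains open.

\subsection*{Notations}
We write $\bT=\R/L\Z$, and $\bar g$ for the average of $g$ over $\bT$. The symbols $\PP$, $\EE$ and $\|\cdot\|_p$, $p<\infty$, refer to all sources of randomness, while $\|g\|_\infty$ is the supremum norm of a function. For laws on $\R$, $d_\infty(\mu,\mu')\le D$ means that they can be coupled to within $D$ almost surely. The letters $b,b_1,b_2,b_3$ denote independent Brownian bridges on $[0,L]$, independent of $\xi$, extended periodically and shifted so that $\bar b=0$. Their covariance function $\Gamma(x)=\EE b(x)b(0)$ satisfies $\int_\bT\Gamma=0$ and $\Gamma(0)-\Gamma(x)\le|x|/2$.

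\section{Preparations}\label{s.prep}

\subsection{The stochastic heat equation}
Let $Z_{t,s}(x,y)$ be the propagator on $\R$ of the It\^o equation $\partial_tZ=\frac12\partial_x^2Z+\xi Z$. We use the following standard facts, see \cite{BC,GK21,CGS} and \cite[Appendix A]{GKw}. The kernel $Z_{t,s}$ is continuous and positive, depends only on the noise in $[s,t]$, and satisfies the Chapman--Kolmogorov identity and
\[
Z_{t,s}(x+L,y+L)=Z_{t,s}(x,y).
\]
For fixed $L$ and $p$, and for $t$ in a bounded interval, $\|Z_{t,0}(x,y)\|_p$ is at most a constant times the heat kernel, and $\int Z_{t,0}(x,0)dx$ has bounded negative moments. We need these bounds only qualitatively. In particular, they justify the differentiations under expectations below.

The law of $Z_{t,0}$ is invariant under translation, reflection, and the time reversal $(x,y)\mapsto(y,x)$. It also has the shear symmetry
\begin{equation}\label{e.shear}
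\big\{Z_{t,0}(x,y)e^{\theta(x-y)-\theta^2t/2}\big\}_{x,y}\law\big\{Z_{t,0}(x-\theta t,y)\big\}_{x,y}.
\end{equation}

Let $\nu_{s,t}$ be the probability measure on $\R$ with density proportional to $Z_{t,s}(\cdot,0)$, and let $M_{s,t}$ and $V_{s,t}$ be its mean and variance. The quenched law of $w_T$ is $\nu_{0,T}$. We abbreviate $M_T=M_{0,T}$ and $V_T=V_{0,T}$, and set
\[
H_T(\theta)=\log\int_\R Z_{T,0}(x,0)e^{\theta x}dx,\qquad M_T(\theta)=H_T'(\theta).
\]
By \eqref{e.shear}, the process $H_T(\theta)-\theta^2T/2$ is stationary in $\theta$. Hence
\begin{equation}\label{e.EV}
M_T(\theta)-\theta T\law M_T,\qquad \EE M_T=0,\qquad \EE V_T=T,\qquad \|w_T\|_2^2=T+\|M_T\|_2^2.
\end{equation}

For $g\in C(\bT)$, define the periodic function
\[
h^\theta_t(x;g)=\log\int_\R Z_{t,0}(x,y)e^{g(y)+\theta(y-x)}dy.
\]
It is the KPZ solution of slope $\theta$ with $\theta x$ subtracted. Define also
\[
P_\theta(g_1,g_2)(x)=g_1(x)+\log\int_0^Le^{(g_2-g_1)(x+r)+\theta r}dr.
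\]

\begin{proposition}[{\cite{BG,FQ}, \cite[Theorems 1.3 and 1.4]{CGS}}]\label{p.inv}
Modulo additive constants, the following hold for every $\theta\in\R$.
\begin{enumerate}
\item[(i)] $h_t^\theta(\cdot\,;b)\law b$.
\item[(ii)] The Markov process $(h^0_t,h^\theta_t)$ has a unique invariant law. It is the law of $(b_1,P_\theta(b_1,b_2))$, and also that of $(P_{-\theta}(b_1,b_2),b_1)$.
\item[(iii)] $P_\theta(\sqrt v\,b_1,\sqrt v\,b_2)\law\sqrt v\,b$ for every $v>0$.
\end{enumerate}
\end{proposition}

The results of \cite{CGS} are stated on the unit torus, for any noise strength and any ordered list of slopes; we have rescaled them. The two descriptions in (ii) correspond to the two orders of the slopes. Item (iii) identifies the second marginal when the noise strength is $\sqrt v$.

\subsection{Almost additivity}
Let $\nu^{x,y}_{s,t}$ be the probability measure that gives the point $x-y+jL$, $j\in\Z$, a mass proportional to $Z_{t,s}(x+jL,y)$. It depends on $x,y$ only modulo $L$. It is the law of the displacement when both endpoints are prescribed on the cylinder.

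\begin{lemma}\label{l.tp}
Fix $s<t$. Almost surely, for all $x,y,x',y'$:
\begin{enumerate}
\item[(i)] $d_\infty(\nu_{s,t}^{x,y},\nu_{s,t}^{x',y'})\le2L$;
\item[(ii)] the variances of $\nu_{s,t}^{x,y}$ and $\nu_{s,t}^{x',y'}$ differ by at most $CL^2$;
\item[(iii)] if $\nu_{s,t}^{x,y}$ has variance $v$, its fourth central moment is at most $3v^2+L^2v$, and its Kolmogorov distance to the Gaussian with the same mean and variance is at most $CL/\sqrt v$.
\end{enumerate}
The same holds with $Z_{t,s}(x,y)$ replaced by $e^{\theta(x-y)}Z_{t,s}(x,y)$.
\end{lemma}

\begin{proof}
The kernel $Z=Z_{t,s}$ is totally positive:
\begin{equation}\label{e.tp}
\det[Z(x_i,y_j)]_{i,j\le n}\ge0\qquad\text{if }x_1<\dots<x_n,\quad y_1<\dots<y_n.
\end{equation}
Indeed, suppose first that the noise is mollified in space. The Feynman--Kac weight of a family of paths does not change when two of them exchange their futures at a meeting time. The Karlin--McGregor argument \cite{KM} then writes the determinant as an integral over non-intersecting paths, as in \cite{OW}. The mollified kernels converge in $L^2(\PP)$ at each point and $Z$ is continuous, so \eqref{e.tp} follows. The tilted kernel is also periodic and totally positive, and the argument below applies to it unchanged.

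We compare $(x,y)$ with $(x',y)$, where $x<x'<x+L$. A change of $y$ is treated in the same way. Put
\[
a_j=Z(x+jL,y)=Z(x,y-jL),\qquad a_j'=Z(x',y-jL).
\]
By \eqref{e.tp} with $n=2$, both $a_j'/a_j$ and $a_{j+1}/a_j'$ are nonincreasing in $j$. Let $J,J'$ have laws proportional to $(a_j),(a_j')$. Then $J-1\le J'\le J$ in the stochastic order, hence almost surely under the quantile coupling. So $|(x+JL)-(x'+J'L)|\le L$, which gives (i).

The series $f(z)=\sum a_jz^j$ and $\tilde f(z)=\sum a_j'z^j$ converge for all $z\ne0$. For $x=y=0$ this follows from the moment bound, and the monotonicity of the ratios extends it to all $x,y$. For $\lambda\ge0$, let $c_j=a_j+\lambda a_j'$. Then
\[
c_{i-j}=Z(x+iL,y+jL)+\lambda Z(x'+iL,y+jL).
\]
Expanding a minor of $(c_{i-j})$ row by row, we see from \eqref{e.tp} that it is nonnegative. Edrei's theorem \cite{E} says that, if a Toeplitz matrix $(c_{i-j})_{i,j\in\Z}$ has nonnegative minors and $\sum c_jz^j$ converges for all $z\neq0$, then
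\begin{equation}\label{e.edrei}
\sum_jc_jz^j=Az^ke^{qz+q'/z}\prod_i(1+\alpha_iz)\prod_i(1+\alpha_i'/z),
\end{equation}
with $k\in\Z$, $A,q,q',\alpha_i,\alpha_i'\ge0$ and $\sum(\alpha_i+\alpha_i')<\infty$.

Taking $\lambda=0$ shows that $J-k$ is a sum of independent Bernoulli and Poisson variables with signs. Its fourth cumulant is at most its variance. Together with the Berry--Esseen theorem, this proves (iii).

By \eqref{e.edrei}, neither $\tilde f$ nor any $f+\lambda\tilde f$ vanishes off $(-\infty,0]$. So $\tilde f/f$ maps the slit plane into itself. The principal logarithm $\psi(z)=\log(\tilde f/f)(e^z)$ is therefore holomorphic in the strip $|\mathrm{Im}\,z|<\pi$, with $|\mathrm{Im}\,\psi|<\pi$. The Borel--Carath\'eodory inequality gives $|\psi''(0)|\le C$. Since $\psi''(0)=\Var J'-\Var J$, we obtain (ii).
\end{proof}

\begin{proposition}\label{p.add}
For $s<t<u$, almost surely,
\[
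d_\infty(\nu_{s,u},\nu_{s,t}*\nu_{t,u})\le4L,\quad |M_{s,u}-M_{s,t}-M_{t,u}|\le4L,\quad |V_{s,u}-V_{s,t}-V_{t,u}|\le CL^2.
\]
The same bounds hold for the measures tilted by $e^{\theta x}$.
\end{proposition}

\begin{proof}
The measure $\nu_{s,t}$ is a mixture of the $\nu^{x,0}_{s,t}$. By Lemma~\ref{l.tp}, it is within distance $2L$ of every $\nu_{s,t}^{x,y}$. By the law of total variance, their variances differ by at most $CL^2$. Chapman--Kolmogorov and periodicity give
\[
Z_{u,s}(z+jL,0)=\int_0^L\sum_iZ_{u,t}(z+(j-i)L,x)Z_{t,s}(x+iL,0)\,dx.
\]
So $\nu_{s,u}$ is a mixture of the convolutions $\nu_{s,t}^{x,0}*\nu^{z,x}_{t,u}$. Each of them is within distance $4L$ of $\nu_{s,t}*\nu_{t,u}$, and has variance within $CL^2$ of $V_{s,t}+V_{t,u}$. The three bounds follow, the last by the law of total variance again.
\end{proof}

\subsection{Moment estimates}

\begin{lemma}\label{l.mom}
For all $L,T>0$, we have $\|M_T\|_4\le C(\sup_{t\le T}\|M_t\|_2+L)$ and $\|V_T\|_4\le C(T+L^2)$.
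\end{lemma}

\begin{proof}
We follow the classical argument of Ottaviani and Hoffmann-J\o rgensen. Let $(N_{s,t},D)$ stand for $(|M_{s,t}|,4L)$ or $(V_{s,t},CL^2)$, with $N_{t,t}=0$. In both cases $|N_{s,u}-N_{s,t}|\le N_{t,u}+D$. Put $A=\sup_{t\le T}\EE N_{0,t}$ and $p(y)=\sup_{t\le T}\PP(N_{0,t}>y)$, so that $p(4A)\le\frac14$.

Fix $t\le T$ and divide $[0,t]$ into $n$ equal steps. For fixed $L$ we have $\EE\int x^4\nu_{0,\delta}(dx)=O(\delta^2)$ as $\delta\to0$. Hence, with probability $1-o(1)$ as $n\to\infty$, every step has $N\le D$.

Let $\tau$ be the first grid time with $N_{0,\tau}>8A+D$. If $\tau\le t$ and $N_{\tau,t}\le4A$, then $N_{0,t}>4A$. By independence, $\frac34\PP(\tau\le t)\le\frac14$. If all steps have $N\le D$ and $\tau\le t$, then $N_{0,\tau}\le8A+3D$. So when all steps have $N\le D$, the inequality $N_{0,t}>y+8A+4D$ with $y\ge0$ forces $\tau\le t$ and $N_{\tau,t}>y$. Letting $n\to\infty$, we get
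\[
p(y+8A+4D)\le\tfrac13p(y).
\]
Thus $N_{0,T}$ has an exponential tail on the scale $A+D$. For the variance, $A=T$ by \eqref{e.EV}.
\end{proof}

\section{The diffusion constants}\label{s.diff}

\subsection{An integration by parts formula}
Let $0<\delta<L/4$, and let $p$ be a smooth probability density on $\bT$ supported in $[-\delta,\delta]$. For $g\in C(\bT)$ and $x\in\bT$, define
\[
z_x=\int_\bT p(y-x)e^{g(y)}dy,\qquad \rho_x(y)=\frac{p(y-x)e^{g(y)}}{z_x},\qquad u_x=\partial_x\log z_x,
\]
\[
K_\delta(g)=\frac1L\int_\bT\log z_x\,dx,\qquad Q_\delta(g)=\frac1{2L}\int_\bT\Big(u_x^2-\int_\bT\rho_x^2\Big)dx.
\]
The function $e^{h^\theta_t}$ solves the heat equation on $\bT$ with generator $\frac12(\partial_x+\theta)^2+\xi$. Apply It\^o's formula to $\log z_x$ and average over $x$. Since $\int u_xdx=0$ and $\int(\partial_x^2z_x)/z_x\,dx=\int u_x^2dx$, we get
\begin{equation}\label{e.ito}
K_\delta(h^\theta_t)-K_\delta(h^\theta_0)=N^\theta_t+\int_0^t\Big(Q_\delta(h_s^\theta)+\frac{\theta^2}2\Big)ds,\qquad N^\theta_t=\int_0^t\!\!\int_\bT k_\delta(h^\theta_s;y)\,\xi(ds,dy).
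\end{equation}
Here $k_\delta(g;y)=L^{-1}\int\rho_x(y)dx$ is the density of the derivative $DK_\delta(g)$. It is bounded by $e^{2\|g-\bar g\|_\infty}/L$ and converges uniformly to $1/L$ as $\delta\to0$. Also $K_\delta(g)\to\bar g$. So for a stationary solution,
\begin{equation}\label{e.B}
N_t^\theta\to B_t/L\quad\text{in }L^2(\PP),\qquad\text{where }B_t=\int_0^t\!\!\int_\bT\xi,\quad \Var B_t=Lt.
\end{equation}

Let $\cC$ be the class of $C^2$ functionals $\Phi$ on $C(\bT)$ that are invariant under adding constants, and whose derivatives $D\Phi(g)$, $D^2\Phi(g)$ are signed measures on $\bT$, $\bT^2$ of bounded total variation. Let $\|\Phi\|_\cC$ be the supremum over $g$ of the sum of the two total variations. For a functional $g\mapsto\log\int e^gd\mu$, the first derivative is a probability measure and the second is its covariance form. Hence the difference of two averages of such functionals lies in $\cC$, with norm at most $6$.

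\begin{lemma}\label{l.ibp}
For $\Phi\in\cC$,
\[
\Big|\Cov\big(Q_\delta(b),\Phi(b)\big)-\frac1{2L}\EE\,D\Phi(b)[b]\Big|\le\frac{C\delta}L\|\Phi\|_\cC.
\]
\end{lemma}

\begin{proof}
Let $(e_k)$ be the real trigonometric orthonormal basis of the mean-zero functions on $\bT$, and let $E_k$ be the mean-zero primitive of $e_k$. Then $b=\sum\gamma_kE_k$ with independent standard Gaussians $\gamma_k$. Let $b_n$ be the partial sum over the first $n$ frequencies, with both the sine and the cosine included. Then $b_n\to b$ uniformly, and $\sup_n\|b_n\|_\infty$ has Gaussian tails. The corresponding partial sums
\[
S_n(y-z)=\sum E_k(y)e_k(z)
\]
are odd. They converge in $L^2$ to the periodic function $S$ equal to $\frac12-y/L$ on $(0,L)$.

Fix $x$, write $\rho=\rho_x$, $u=u_x$, and set
\[
U=S*\rho,\qquad\tilde U=S*(\rho U).
\]
Then $U'=\rho-1/L$, and $\int\rho U=0$ because $S$ is odd. Since $D\rho[f]=\rho(f-\int\rho f)$, we also have $DU[U]=\tilde U$.

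Let $\phi$ be $\rho$ or $\rho U$. Let $\Psi$ be a $C^1$ functional that grows, with its derivative, at most exponentially in $\|g\|_\infty$. Gaussian integration by parts in the $\gamma_k$ gives, with everything evaluated at $g=b_n$,
\begin{equation}\label{e.fd}
\EE\Big[\Psi\Big(\int\phi\,b_n'-\tau_n\Big)\Big]=\EE\,D\Psi[S_n*\phi],\qquad\tau_n=\sum_k\int e_k\,D\phi[E_k].
\end{equation}
To compute $\tau_n$, put $U_n=S_n*\rho$ and note that
\[
\sum_ke_k(y)\Big(E_k(z)-\int\rho E_k\Big)=S_n(z-y)+U_n(y).
\]

For $\phi=\rho$, we have $\int\rho\,b_n'=u$ and $\tau_n=\int\rho U_n=0$. Letting $n\to\infty$,
\begin{equation}\label{e.ibp1}
\EE[\Psi u]=\EE\,D\Psi[U].
\end{equation}

For $\phi=\rho U$, an integration by parts in $y$ gives $\int\rho U b_n'=Du[U]-\int\rho^2+1/L$. Moreover,
\begin{align*}
\tau_n&=\int\rho UU_n+\iint S(y-z)\big(S_n(z-y)+U_n(y)\big)\rho(y)\rho(z)dydz\\
&\longrightarrow2\int\rho U^2-\iint S(y-z)^2\rho(y)\rho(z)dydz\\
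&\qquad=-\iint\big(S(y-z)-U(y)+U(z)\big)^2\rho(y)\rho(z)dydz.
\end{align*}
For $z<y<z+L$, the last bracket equals $\frac12-\int_z^y\rho$. Under $\rho\otimes\rho$ it is uniform on $[-\frac12,\frac12]$, so the limit is $-\frac1{12}$. Thus
\begin{equation}\label{e.ibp2}
\EE\Big[\Psi\Big(Du[U]-\int\rho^2+\frac1L+\frac1{12}\Big)\Big]=\EE\,D\Psi[\tilde U].
\end{equation}

Apply \eqref{e.ibp1} to $\Psi=u\Phi$, and then to $\Psi=D\Phi[U]$. This gives
\[
\EE[u^2\Phi]=\EE\big[\Phi\,Du[U]+D^2\Phi[U,U]+D\Phi[\tilde U]\big].
\]
Add \eqref{e.ibp2} with $\Psi=\Phi$:
\[
\EE\Big[\Phi\Big(u^2-\int\rho^2+\frac1L+\frac1{12}\Big)\Big]=\EE\big[D^2\Phi[U,U]+2D\Phi[\tilde U]\big].
\]
Taking $\Phi=1$ shows that the left side is the covariance of $\Phi$ and $u^2-\int\rho^2$.

It remains to average over $x$. Both $U_x$ and $\tilde U_x$ are bounded by $1$. If $y$ is at distance more than $\delta$ from $x$ on $\bT$, then $U_x(y)=S(y-x)+O(\delta/L)$ and $\tilde U_x(y)=O(\delta/L)$. Also $\int S(y-x)S(y'-x)dx=\sum E_k(y)E_k(y')=\Gamma(y-y')$. Therefore, uniformly in $g,y,y'$,
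\[
\frac1L\int U_x(y)U_x(y')dx=\frac{\Gamma(y-y')}L+O\Big(\frac\delta L\Big),\qquad\frac1L\int|\tilde U_x(y)|dx=O\Big(\frac\delta L\Big).
\]
Finally, $\EE\iint\Gamma(y-y')D^2\Phi(b)(dy,dy')=\EE\,D\Phi(b)[b]$ by Gaussian integration by parts.
\end{proof}

\subsection{The covariance of two free energies}
Define
\[
\lambda(v,\theta)=\EE\log\int_0^Le^{\sqrt v\,b(r)+\theta r}dr,\qquad\lambda'=\partial_v\lambda.
\]
By reflection, $\lambda(v,-\theta)=\lambda(v,\theta)-\theta L$, so $\lambda'$ is even in $\theta$.

\begin{proposition}\label{p.R}
The limit $R(\theta)$ exists and equals $L^{-1}\big(1+2\lambda'(2,\theta)\big)$.
\end{proposition}

\begin{proof}
\emph{Step 1. Martingales.} Let $F(g)=\EE\log\int_\bT e^{g+b}$ for deterministic $g$; this is the corrector of \cite{DGK,GKs}. By periodicity,
\[
\int_\bT e^{b(x)+h^\theta_t(x;g)}dx=\int_\bT e^{g(y)}\Big(\int_\R Z_{t,0}(x,y)e^{b(x)-\theta(x-y)}dx\Big)dy.
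\]
By time reversal, the inner integral has the law of $\exp h_t^{-\theta}(y;b)$, as a process in $y$. Proposition~\ref{p.inv}(i) now shows that $\EE F(h^\theta_t(\cdot\,;g))-F(g)$ does not depend on $g$.

Start $(h^0_t,h^\theta_t)$ from the invariant law, with $\bar h^0_0=\bar h^\theta_0=0$. For $i\in\{0,\theta\}$, let $Y^i_t$ be $F(h^i_t)-F(h^i_0)$ minus its mean. Then $(Y^0,Y^\theta)$ is a continuous square integrable martingale with stationary increments.

By time reversal, $(H_T(0),H_T(\theta))$ has the law of $(h_T^0(0;0),h^\theta_T(0;0))$. The difference between $h^i_T(0;0)$ and $h_T^i(0)$ is at most $\|h_0^i\|_\infty$. The law of $h_T^i(0)-F(h^i_T)$ does not depend on $T$. So, after centering, $h_T^i(0;0)-Y^i_T$ is bounded in $L^2(\PP)$. It follows that $R(\theta)$ exists and equals $\EE[Y^0_1Y_1^\theta]$.

Adding a constant $a$ to the noise multiplies $Z_{1,0}$ by $e^a$, and so adds $a$ to $Y^i_1$. By the Cameron--Martin formula, $\EE[Y_1^iB_1]=1$. Hence
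\begin{equation}\label{e.YB}
\EE\big[(Y_1^0-B_1/L)(Y^\theta_1-B_1/L)\big]=R(\theta)-1/L.
\end{equation}

\emph{Step 2. A linear formula.} The functional $G_\delta=F-K_\delta$ belongs to $\cC$, so the pair $(G_\delta(h^0_t),G_\delta(h^\theta_t))$ is stationary. By \eqref{e.ito}, and because $\EE G_\delta(h_t^i)$ is constant,
\[
dG_\delta(h^i_t)=d(Y^i_t-N^i_t)-\big(Q_\delta(h^i_t)-\EE Q_\delta(b)\big)dt.
\]
The expectation of $G_\delta(h^0_t)G_\delta(h^\theta_t)$ is also constant. It\^o's product rule therefore yields
\begin{equation}\label{e.prod}
\EE\big[(Y^0_1-N^0_1)(Y_1^\theta-N_1^\theta)\big]=\Cov\big(Q_\delta(h_0^0),G_\delta(h_0^\theta)\big)+\Cov\big(Q_\delta(h_0^\theta),G_\delta(h_0^0)\big).
\end{equation}
As $\delta\to0$, the left side tends to $R(\theta)-1/L$, by \eqref{e.B} and \eqref{e.YB}.

By Proposition~\ref{p.inv}(ii), the right side is the sum over both signs of $\Cov(Q_\delta(b),\Phi^{\pm\theta}_\delta(b))$, where
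\[
\Phi^\theta_\delta(g)=\EE\,G_\delta(P_\theta(g,b_2)).
\]
Since $P_\theta(g,b_2)(x)$ has the form $g(x)+\log\int e^{-g}d\mu_x$, the chain rule gives $\|\Phi_\delta^\theta\|_\cC\le C$. Define $\Phi_0^\theta$ in the same way from $G_0(g)=F(g)-\bar g$. Since $k_\delta\to1/L$, we have $D\Phi_\delta^\theta(b)[b]\to D\Phi_0^\theta(b)[b]$, and these quantities are bounded by $2\|\Phi_\delta^\theta\|_\cC\|b\|_\infty$. Lemma~\ref{l.ibp} and dominated convergence give
\begin{equation}\label{e.lin}
R(\theta)=\frac1L+\frac1L\sum_\pm\partial_v\EE\,\Phi_0^{\pm\theta}(\sqrt v\,b)\Big|_{v=1}.
\end{equation}

\emph{Step 3. A symmetry.} Let
\[
I(g_1,g_2,g_3)=\log\int_\bT\int_0^Le^{g_3(x)+g_1(x)-g_1(x+r)+g_2(x+r)+\theta r}drdx=\log\int_\bT e^{g_3+P_\theta(g_1,g_2)},
\]
and $n(v_1,v_2,v_3)=\EE I(\sqrt{v_1}b_1,\sqrt{v_2}b_2,\sqrt{v_3}b_3)$. This is a $C^1$ function of $v_1,v_2,v_3>0$. The expectation of $P_\theta(\sqrt{v_1}b_1,\sqrt{v_2}b_2)(x)$ equals $\lambda(v_1+v_2,\theta)$ for every $x$. Hence
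\[
\EE\,\Phi_0^\theta(\sqrt v\,b)=n(v,1,1)-\lambda(v+1,\theta).
\]
Proposition~\ref{p.inv}(iii) evaluates $n$ when its first two arguments agree:
\[
n(v,v,v_3)=\lambda(v+v_3,0)+\lambda(2v,\theta).
\]
Write $\check g(x)=g(-x)$. The substitution $x\mapsto-x-r$ shows that $I(g_1,g_2,g_3)=I(-\check g_1,\check g_3,\check g_2)$. So $n$ is symmetric in $v_2$ and $v_3$. At the point $(1,1,1)$ we conclude that
\[
\partial_2n=\partial_3n=\lambda'(2,0),\qquad\partial_1n+\partial_2n=\lambda'(2,0)+2\lambda'(2,\theta).
\]
Thus $\partial_1n=2\lambda'(2,\theta)$, and each term of the sum in \eqref{e.lin} equals $\lambda'(2,\theta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.exact}}
By Brownian scaling, $\lambda(v,\theta)=\log L+\Lambda(vL,\theta L)$ for a function $\Lambda$ that does not depend on $L$. Also $\ell(L,m)=\log L+\Lambda(2L,m)$. So Proposition~\ref{p.R} is the identity \eqref{e.key}.

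For a standard Brownian motion $\mathsf B$ and $\alpha\geq 0$, the following formula is known \cite[Section 5]{MY}:
\[
\EE\Big[\exp\Big(-\frac{\alpha}{\int_0^te^{2\mathsf B_s}ds}\Big)\,\Big|\,\mathsf B_t=x\Big]=\exp\Big(-\frac{\operatorname{arccosh}^2(\alpha e^{-x}+\cosh x)-x^2}{2t}\Big).
\]
Take $t=L/2$ and $x=m/2$. For $J=\int_0^Le^X$, with $X$ as in \eqref{e.key}, this reads
\[
\EE e^{-\alpha(s)/J}=e^{-s/L},\qquad\alpha(s)=2e^{m/2}\Big(\cosh\sqrt{s+m^2/4}-\cosh\frac m2\Big),\quad s\ge0.
\]
The function $\alpha(s)$ does not involve $L$. Since $\log J=\int_0^\infty(e^{-\alpha/J}-e^{-\alpha})\,d\alpha/\alpha$, we obtain
\[
\ell(L,m)-\ell(L',m)=\int_0^\infty(e^{-s/L}-e^{-s/L'})\,\partial_s\log\alpha(s)\,ds,
\]
and therefore
\begin{equation}\label{e.Rs}
R(\theta)=\frac1{L^2}\int_0^\infty e^{-s/L}\,s\,\partial_s\log\big(\kappa(s+\mu)-\kappa(\mu)\big)ds,\qquad\kappa(s)=\cosh\sqrt s,\quad\mu=\frac{\theta^2L^2}4.
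\end{equation}
With $m=|\theta|L$ and $s=t(t+m)$, the argument of the logarithm is $2\sinh\frac t2\sinh\frac{t+m}2$. This proves \eqref{e.R} and \eqref{e.Sigma}.

Next, let
\[
G(s)=\frac{\sqrt s}2\coth\frac{\sqrt s}2=1+\sum_{n\ge1}\frac{2s}{s+4\pi^2n^2}.
\]
The factor multiplying $e^{-s/L}$ in \eqref{e.Rs} is smooth in $\mu\ge0$, with derivatives of polynomial growth in $s$. At $\mu=0$ it equals $G(s)$. Also at $\mu=0$,
\[
\partial_\mu\log\big(\kappa(s+\mu)-\kappa(\mu)\big)=\frac{\kappa'(s)-\frac12}{\kappa(s)-1}=2G'(s).
\]
Since $\partial_\theta^2=\frac12L^2\partial_\mu$ at $\theta=0$, we find
\begin{equation}\label{e.G}
1-R''(0)=1-\int_0^\infty e^{-s/L}sG''(s)ds=\frac1L\int_0^\infty e^{-s/L}\big(G(s)-sG'(s)\big)ds.
\end{equation}
The substitution $s=4r^2$ turns the last integral into \eqref{e.sigma}. On the other hand, $\Sigma^2(L)=L^{-1}\int_0^\infty e^{-s}G(Ls)ds$, and applying $-L^2\partial_L$ to it gives the same integral. This proves \eqref{e.brunet}. \qed

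\medskip
Because $G''<0$, formula \eqref{e.G} shows that $\sigma^2(L)$ is increasing and larger than $1$. Its behavior for large $L$ follows from \eqref{e.sigma}, since $r^2(\coth r-1)+r^3/\sinh^2r$ is integrable.

\subsection{The variance of the endpoint}

\begin{proposition}\label{p.var}
Let $a^2=\sigma^2(L)-1$. For all $L,T>0$,
\[
\big|\|M_T\|_2-a\sqrt T\big|\le CL,\qquad\big|\|w_T\|_2-\sigma\sqrt T\big|\le CL,
\]
\[
\|M_T\|_4\le C(a\sqrt T+L),\qquad\|w_T\|_4\le C(\sigma\sqrt T+L).
\]
\end{proposition}

\begin{proof}
Let $R_T(\theta)=T^{-1}\Cov(H_T(0),H_T(\theta))$, which is an even $C^2$ function. Set $X_T^\pm=M_T(0)\pm(M_T(\theta)-\theta T)$. By stationarity in $\theta$,
\[
-R_T''(\theta)=\frac1T\Cov(M_T(0),M_T(\theta))=\frac{\|X^+_T\|_2^2-\|X_T^-\|^2_2}{4T}.
\]
By Proposition~\ref{p.add}, $X^\pm_{2T}$ is within $8L$ of a sum of two independent copies of the centered variable $X_T^\pm$. Hence
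\[
\Big|\frac{\|X_{2T}^\pm\|_2}{\sqrt{2T}}-\frac{\|X_T^\pm\|_2}{\sqrt T}\Big|\le\frac{8L}{\sqrt{2T}}.
\]
Along the times $2^jT$ these ratios therefore converge uniformly in $\theta$, to limits within $CL/\sqrt T$ of their values at time $T$. They are bounded in $\theta$ by \eqref{e.EV}. So $R''_{2^jT}$ converges uniformly. Since $R_{2^jT}\to R$ pointwise, the limit is $R''$. Taking $\theta=0$ and using $-R''(0)=a^2$, we get the first bound. The second follows from \eqref{e.EV}, and the third from Lemma~\ref{l.mom}.

Finally, $\nu_{0,T}$ is within distance $2L$ of $\nu^{0,0}_{0,T}$, whose variance is at most $V_T+CL^2$. Lemma~\ref{l.tp}(iii) gives $\int x^4\nu_{0,T}(dx)\le C(M_T^4+V_T^2+L^4)$. Lemma~\ref{l.mom} now gives the fourth bound.
\end{proof}

\section{Proof of the central limit theorems}\label{s.clt}

\subsection{A Berry--Esseen bound under doubling}

\begin{lemma}\label{l.be}
Let $(X_T)_{T>0}$ be symmetric random variables, and let $a,D>0$. Suppose that, for all $T$, $X_{2T}$ can be coupled to within $D$ with a sum of two independent copies of $X_T$, and that
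\[
\big|\|X_T\|_2-a\sqrt T\big|\le D,\qquad\|X_T\|_4\le C_1(a\sqrt T+D).
\]
Then $\dK(X_T/(a\sqrt T))\le CD/(a\sqrt T)$, where $C$ depends only on $C_1$.
\end{lemma}

\begin{proof}
Rescale so that $D=1$, and index the variables by $s=a\sqrt T$. We may assume $s\ge1$. Thus $X_{\sqrt2s}$ is within $1$ of $Y=X_s+X_s'$. Set
\[
\varphi_s(k)=\EE\cos(kX_s),\quad\psi_s(k)=e^{-s^2k^2/2},\quad e_s=|\varphi_s-\psi_s|,\quad v_s=\EE X_s^2=s^2+O(s).
\]

\emph{Step 1. We show that $e_s(k)\le C|k|$ for all $s\ge1$ and all $k$.} Let
\[
f(x)=\cos kx-1+\tfrac12k^2x^2,\qquad g(v)=e^{-vk^2/2}-1+\tfrac12k^2v.
\]
Then $|f'(x)|\le k^4|x|^3$ and $|g'(v)|\le k^4v$. Put $r_s=\varphi_s-e^{-v_sk^2/2}$. We have
\[
r_{\sqrt2s}=\EE f(X_{\sqrt2s})-g(v_{\sqrt2s}),\qquad\varphi_s^2-e^{-v_sk^2}=\EE f(Y)-g(2v_s).
\]
The two right sides differ by at most $Ck^4s^3$, so $|r_{\sqrt2s}|\le2|r_s|+Ck^4s^3$. For $s\in[1,\sqrt2]$ we have $|r_s|\le Ck^4$. As $2<(\sqrt2)^3$, induction gives $|r_s|\le Ck^4s^3$ for all $s\ge1$. Hence $e_s(k)\le C(k^4s^3+k^2s)$.

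It follows that $e_s(k)\le C_2|k|$ whenever $|k|s\le4$, for some $C_2\ge2$. For larger $s$ we use
\[
e_{\sqrt2s}\le e_s(e_s+2\psi_s)+|k|.
\]
Suppose $|k|\le1/(4C_2)$. If $|k|s\ge4/\sqrt2$, then $2\psi_s\le\frac14$. So $e_s\le C_2|k|$ implies $e_{\sqrt2s}\le\frac12C_2|k|+|k|\le C_2|k|$, and the bound propagates to all $s$. For $|k|>1/(4C_2)$ the claim follows from $e_s\le2$.

\emph{Step 2. Smoothing.} Beurling's function \cite{V} provides $\chi_-\le\mathbf 1_{[0,\infty)}\le\chi_+$ such that $\chi_+-\chi_-$ is integrable, and the derivatives $\chi_\pm'$ are integrable with Fourier transforms supported in $[-1,1]$. For $q\in(0,1]$, let $\chi^q_\pm(x)=\chi_\pm(q(x\pm1))$. Then $\int(\chi^q_+-\chi^q_-)\le C/q$, and
\[
\chi^q_-(x-Y)\le\mathbf 1\{X_{\sqrt2s}\le x\}\le\chi_+^q(x-Y).
\]
Let $\Delta_s$ be the difference between the distribution functions of $X_s$ and $N(0,s^2)$, and let $\mathcal N\sim N(0,2s^2)$. We obtain
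\begin{equation}\label{e.smooth}
|\Delta_{\sqrt2s}(x)|\le\sum_\pm\big|\EE\chi_\pm^q(x-Y)-\EE\chi^q_\pm(x-\mathcal N)\big|+\EE(\chi^q_+-\chi^q_-)(x-\mathcal N).
\end{equation}
The last term has supremum at most $C/(qs)$, and $L^2(\R)$ norm at most $C/(q\sqrt s)$. Each difference in the sum has a Fourier transform supported in $[-q,q]$ and bounded by $C(2\psi_se_s+e_s^2)/|k|$, with $C$ independent of $q$.

Let $\eta_s^2=\int\Delta_s^2=(2\pi)^{-1}\int e_s^2k^{-2}dk$. By Plancherel's identity and Step 1,
\[
\eta_{\sqrt2s}\le Cq\,\eta_s+\frac C{q\sqrt s}.
\]
Fix $q$ with $Cq\le\frac12$. Since $\eta_s\le C$ for $s\in[1,\sqrt2]$, induction gives $\eta_s\le C/\sqrt s$. Now take the supremum in \eqref{e.smooth} and use Fourier inversion:
\[
\sup|\Delta_{\sqrt2s}|\le C\int_{-q}^q\frac{2\psi_se_s+e_s^2}{|k|}dk+\frac Cs\le\frac Cs+C\eta_s^2\le\frac Cs.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t.annealed}}
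The annealed law of $w_T$ is symmetric. The random measures $\nu_{0,T}$ and $\nu_{T,2T}$ are independent and identically distributed, so the average of their convolution is the convolution square of the annealed law. Propositions~\ref{p.add} and~\ref{p.var} thus verify the hypotheses of Lemma~\ref{l.be}, with $a=\sigma$ and $D=CL$. This proves the statements about $w_T$.

The upper bound for $W_T$ follows because $|LW_T-w_T|\le L$. The variable $LW_T/(\sigma\sqrt T)$ gives no mass to $(0,\eps)$, whereas $N(0,1)$ gives this interval a mass at least $c\min(1,\eps)$. This is the lower bound. Finally, $\eps^2\asymp L^{3/2}/T$ for $L\ge1$. \qed

\subsection{Proof of Theorem~\ref{t.quenched}}
The bound for $M_T$ is Lemma~\ref{l.be}, whose hypotheses again follow from reflection symmetry and Propositions~\ref{p.add} and~\ref{p.var}. The lower bound on $d_T'$ holds because $(LW_T-M_T)/\sqrt T$ lives on a translate of $(L/\sqrt T)\Z$.

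The quenched laws of $w_T$ and $LW_T$ are within distance $3L$ of $\nu_{0,T}^{0,0}$. The latter has mean $M_T+O(L)$ and variance $V_T+O(L^2)$. Lemma~\ref{l.tp}(iii) therefore gives
\begin{equation}\label{e.dT}
d_T+d_T'\le C\Big(\frac L{\sqrt T}+\Big|\frac{V_T}T-1\Big|\Big).
\end{equation}
(This is trivial unless both terms on the right are small, and then the variance of $\nu_{0,T}^{0,0}$ is comparable to $T$.)

By Proposition~\ref{p.add} and \eqref{e.EV},
\[
\|V_{2T}-2T\|_2\le\sqrt2\,\|V_T-T\|_2+CL^2.
\]
By Lemma~\ref{l.mom}, $\|V_T-T\|_2\le CL^2$ for $T\in[L^2,2L^2]$. Iterating, we get $\|V_T-T\|_2\le CL\sqrt T$ for all $T\ge L^2$. With \eqref{e.dT}, this proves the bound in expectation, which is trivial for $T<L^2$.

Now fix $L$ and an integer $\tau\geq1$. By Proposition~\ref{p.add}, $V_{n\tau}$ is within $CnL^2$ of a sum of $n$ independent copies of $V_\tau$. For integers $T\in[n\tau,(n+1)\tau]$ we also have $V_{n\tau}-CL^2\le V_T\le V_{(n+1)\tau}+CL^2$. The strong law of large numbers gives $\limsup|V_T/T-1|\le CL^2/\tau$ almost surely. Let $\tau\to\infty$ and use \eqref{e.dT}. \qed

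\section{Proof of Theorem~\ref{t.cross}}\label{s.short}

For $L\ge1$ we have $\sigma^2(L)\asymp\sqrt L$. By Proposition~\ref{p.var}, there is an absolute constant $A\ge1$ such that $\|w_T\|_2^2\asymp T\sqrt L$ whenever $T\ge AL^{3/2}$. It remains to show that
\[
\|w_T\|_2\asymp r:=T^{2/3}\qquad\text{for }1\le T\le AL^{3/2}.
\]
We assume these restrictions throughout the section. They imply $r\le A^{2/3}L$ and $T/\sqrt L\le Cr$.

\subsection{The stationary polymer}
Let $\nu^b$ be the probability measure with density proportional to $Z_{T,0}(x,0)e^{b(x)}$, and let $X$ be a sample from its annealed version. Set
\[
H^b(\theta)=\log\int_\R Z_{T,0}(x,0)e^{b(x)-b(0)+\theta x}dx.
\]

\begin{lemma}\label{l.stat}
We have $\|X\|_2\le Cr$, and $\|H^b(\theta)-H^b(0)\|_2\le C\sqrt r$ for $|\theta|\le2/\sqrt r$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{e.varH}
\Var H^b(0)\le C(\|X\|_2+r).
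\end{equation}
Let $h_t=h_t^0(\cdot\,;b)$ and $g_T=h_T-\bar h_T$. By time reversal,
\[
H^b(0)\law h_T(0)-b(0)=\bar h_T+\big(g_T(0)-b(0)\big).
\]
Gaussian integration by parts in $b$ gives $\EE[h_T(x)b(0)]=\EE\Gamma(x+X)$. The average of this over $x$ vanishes, so $\EE[g_T(0)b(0)]=\EE\Gamma(X)$. Since $g_T\law b$,
\[
\EE\big(g_T(0)-b(0)\big)^2=2\EE\big(\Gamma(0)-\Gamma(X)\big)\le\|X\|_2.
\]

To estimate $\bar h_T$, put $\hat Q_t=Q_\delta(h_t)-\EE Q_\delta(b)$. By \eqref{e.ito}, the Markov property and stationarity,
\[
\EE\Big(\int_0^T\hat Q_tdt\Big)^2=2\int_0^T\EE\big[\hat Q_t\big(K_\delta(h_T)-K_\delta(h_t)\big)\big]dt=2\int_0^T\Cov\big(Q_\delta(b),\Psi_s(b)\big)ds,
\]
where $\Psi_s(g)=\EE K_\delta(h^0_s(\cdot\,;g))-K_\delta(g)$. This is a difference of two averages of functionals $\log\int e^gd\mu$. Hence $\|\Psi_s\|_\cC\le6$ and $|D\Psi_s(b)[b]|\le2\|b\|_\infty$. Since $\EE\|b\|_\infty\le C\sqrt L$, Lemma~\ref{l.ibp} bounds the covariance by $C/\sqrt L+C\delta/L$. Letting $\delta\to0$ in \eqref{e.ito} and using \eqref{e.B}, we get
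\[
\Var\bar h_T\le 2T/L+CT/\sqrt L\le Cr.
\]
This proves \eqref{e.varH}.

By \eqref{e.shear} and the translation invariance of $b$,
\[
H^b(\theta)-\tfrac12\theta^2T-\big(b(\theta T)-b(0)\big)\law H^b(0).
\]
Taking expectations and differentiating twice shows that the variance of $\nu^b$ has mean $T$. The same identity and \eqref{e.varH} give, for $|\theta|\le2/\sqrt r$,
\begin{equation}\label{e.incr}
\|H^b(\theta)-H^b(0)\|_2\le\tfrac12\theta^2T+\sqrt{|\theta|T}+2\sqrt{\Var H^b(0)}\le C\sqrt{r+\|X\|_2}.
\end{equation}
By convexity, the mean of $\nu^b$ is at most $\sqrt r\max_\pm|H^b(\pm1/\sqrt r)-H^b(0)|$ in absolute value. Therefore $\|X\|_2^2\le T+Cr(r+\|X\|_2)$. Since $\|X\|_2$ is finite and $T\le r^2$, we conclude that $\|X\|_2\le Cr$. Inserting this in \eqref{e.incr} finishes the proof.
\end{proof}

\subsection{The upper bound}
Let $\theta=1/\sqrt r$ and $\Xi=\sup_{x\in\R}(|b(x)-b(0)|-\theta|x|)$. By periodicity, the supremum may be restricted to $|x|\le L/2$. On each half of this interval, the law of $b-b(0)$ has density at most $\sqrt2$ with respect to Wiener measure. So $\PP(\Xi>y)\le Ce^{-2\theta y}$, and $\|\Xi\|_2\le C\sqrt r$.

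The inequality $e^{\theta x}\le e^{\Xi+b(x)-b(0)}(1+e^{2\theta x})$ gives
\[
H_T(\theta)\le\Xi+\log2+\max\big(H^b(0),H^b(2\theta)\big).
\]
Jensen's inequality gives
\[
H_T(0)\ge H^b(0)-\int\big(b(x)-b(0)\big)\nu^b(dx)\ge H^b(0)-\Xi-\theta\int|x|\,\nu^b(dx).
\]
By convexity, $\theta M_T\le H_T(\theta)-H_T(0)$. Lemma~\ref{l.stat} now shows that the positive part of $\theta M_T$ has $L^2$ norm at most $C\sqrt r$. By symmetry, $\|M_T\|_2\le Cr$, and \eqref{e.EV} gives $\|w_T\|_2\le Cr$.

\subsection{The lower bound}
Write $Z=Z_{T,0}$ and $\zeta(x)=\log Z(x,0)$. We first compare the increments of $\zeta$ with Brownian ones. Let $\theta=\Lambda_0/\sqrt r$ for a large absolute constant $\Lambda_0$, and set
\[
f_\pm(x)=\log\int_\R Z(x,y)e^{b(y)\pm\theta y}dy,\qquad\pi_x^\pm(dy)=Z(x,y)e^{b(y)\pm\theta y-f_\pm(x)}dy.
\]
By Proposition~\ref{p.inv}(i), the increments of $f_\pm$ are those of a bridge with drift $\pm\theta$. By \eqref{e.shear}, the annealed version of $\pi_x^\pm$ is the law of $x\pm\Lambda_0r+X$. Lemma~\ref{l.stat} lets us fix $\Lambda_0$ so that the event
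\[
\mathcal E=\big\{\pi^+_{-r}([0,\infty))\ge\tfrac12,\ \ \pi^-_r((-\infty,0])\ge\tfrac12\big\}
\]
has probability at least $\frac9{10}$.

By \eqref{e.tp}, the measures $\pi_x^\pm$ increase stochastically with $x$. Also, for $x<x'$, we have $Z(x',0)Z(x,y)\le Z(x,0)Z(x',y)$ when $y\ge0$, and the reverse inequality when $y\le0$. Integrate these against $e^{b(y)+\theta y}$ and $e^{b(y)-\theta y}$, respectively. On $\mathcal E$ we get, for $-r\le x<x'\le r$,
\begin{equation}\label{e.sand}
f_-(x')-f_-(x)-\log2\le\zeta(x')-\zeta(x)\le f_+(x')-f_+(x)+\log2.
\end{equation}

Fix $\alpha\in(0,\frac1{100}]$ with $\Lambda_0\sqrt\alpha\le\frac1{10}$ and $\alpha A^{2/3}\le\frac12$. Then $f_-(\alpha r)-f_-(0)$ is Gaussian, with mean at least $-\sqrt{\alpha r}/10$ and variance at least $\alpha r/2$. It exceeds $\sqrt{\alpha r}/10$ with probability at least $\frac13$. Hence
\begin{equation}\label{e.big}
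\PP\big(\mathcal E,\ \zeta(\alpha r)-\zeta(0)\ge\tfrac1{10}\sqrt{\alpha r}-\log2\big)\ge\tfrac15.
\end{equation}

Suppose that $\eta=\|w_T\|_2/r\to0$ along some sequence of admissible pairs $(L,T)$. Then $r\to\infty$, because $\|w_T\|_2^2\ge T=r^{3/2}$. Let $I=[-\sqrt\eta\,r,\sqrt\eta\,r]$ and $\theta_1=\alpha/\sqrt r$. With probability tending to one, $\nu_{0,T}(I)\ge\frac12$, and then
\[
H_T(0)\le\log(2|I|)+\max_I\zeta.
\]
For small $\eta$ the interval $\alpha r+I$ lies in $[0,r]$, so
\[
H_T(\theta_1)\ge\log|I|+\min_{\alpha r+I}\zeta.
\]
By \eqref{e.sand}, on $\mathcal E$ the oscillations of $\zeta$ over $I$ and over $\alpha r+I$ are $o(\sqrt r)$ in probability. Moreover, by \eqref{e.EV},
\[
\big\|H_T(\theta_1)-H_T(0)-\tfrac12\theta_1^2T\big\|_2\le\theta_1\|M_T\|_2=o(\sqrt r).
\]
Since $\theta_1^2T=\alpha^2\sqrt r$, these estimates give, on $\mathcal E$,
\[
\zeta(\alpha r)-\zeta(0)\le\tfrac12\alpha^2\sqrt r+o(\sqrt r)\qquad\text{in probability}.
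\]
This contradicts \eqref{e.big}, because $\alpha^2/2<\sqrt\alpha/10$. So $\|w_T\|_2\ge cr$, and Theorem~\ref{t.cross} is proved. \qed

\section{Further discussion}\label{s.dis}

\subsubsection*{The critical window}
When $T\asymp L^{3/2}$ we determine the order of $w_T$, but not its limiting law. One expects a description through a geodesic of the periodic directed landscape, recently constructed in \cite{ACS}. We do not prove this.

\subsubsection*{The rates for the endpoint}
The lower bounds in Theorems~\ref{t.annealed} and~\ref{t.quenched} concern the winding number and use that it is an integer. For the continuous variable $w_T$ we prove only the upper bounds, and its annealed law may approach the Gaussian faster.

\end{document}
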